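\documentclass[11pt,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\BB}{\mathbb B}
\newcommand{\UU}{\mathbb U}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\eh}{\mathrm{\acute eh}}
\newcommand{\proet}{\mathrm{pro\acute et}}
\newcommand{\sn}{\mathrm{sn}}
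\newcommand{\HT}{\mathrm{HT}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Higgs}{\mathsf{Higgs}}
\newcommand{\DH}{\mathcal D_{\mathrm{Higgs}}}
\newcommand{\VB}{\mathsf{VB}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\ho}{\mathbin{\widehat\otimes}}
\newcommand{\iso}{\xrightarrow{\sim}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\RHom}{RHom}

\title{\textsc{On the Lagrangian $p$-adic Simpson correspondence}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the (derived) unipotent $p$-adic Simpson correspondence from the zero section of the cotangent bundle to Lagrangian spectral varieties, with no smallness or properness assumption. On smooth affinoid and Stein spaces every analytic Lagrangian spectral variety is allowed, and up to rescaling no other is. We also show that the monoidal structure of the unipotent correspondence cannot be extended to all Lagrangian Higgs bundles.
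\end{abstract}

\section*{Introduction}

This paper asks which Higgs bundles on a non-proper rigid-analytic space take part in a $p$-adic Simpson correspondence. We work over the completed algebraic closure $C$ of a complete discretely valued field $K/\QQ_p$ with perfect residue field, for instance $C=\mathbf C_p$.

Let $X$ be a smooth rigid space over $C$. Solovera e Nery \cite{SeN} proved that a lift of $X$ to $B_2=B_\dR^+/\xi^2$ identifies locally unipotent Higgs bundles with locally unipotent pro-\'etale vector bundles, and likewise for perfect complexes. The locally unipotent complexes are those supported on the zero section of $T^*X$. We show that the relevant property of the zero section is that it is Lagrangian.

A \emph{spectral variety} is a reduced closed analytic subspace $Z\subset T^*X$ which is finite over $X$. It is \emph{isotropic} if the tautological $1$-form $\lambda$ is closed on its smooth locus, and \emph{Lagrangian} if moreover it has pure dimension $\dim X$. The support of a Higgs bundle is a spectral variety. So is the support of the canonical Higgs field of a pro-\'etale vector bundle. A subscript $Z$ denotes the full subcategory of objects set-theoretically supported on $Z$ (Definition \ref{def:support}).

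\begin{introthm}\label{A}
Let $X$ be a smooth rigid space over $C$ with a flat lift $\wt X$ to $B_2$, and let $Z\subset T^*X$ be an isotropic spectral variety. Assume one of the following:
\begin{enumerate}
\item[(a)] $X$ is affinoid or quasi-Stein (so that a lift always exists);
\item[(b)] $Z$ is \'etale over $X$;
\item[(c)] $X$ and $\wt X$ arise by base change from $K$, and $Z$ is a scalar multiple of a spectral variety defined over $K$.
\end{enumerate}
Then there are equivalences
\[
\Higgs(X)_Z\iso\VB(X_\proet)_Z,\qquad \DH(X)_Z\iso\Perf(X_\proet)_Z
\]
of exact categories and of stable $\infty$-categories. They commute with \'etale localization and preserve the rank and the spectral variety of a bundle. If $Z$ contains the zero section, they can be chosen to preserve the unit, and then they identify Dolbeault cohomology with pro-\'etale cohomology.
\end{introthm}

For the zero section the equivalence is canonical and symmetric monoidal, and we recover the theorem of \cite{SeN} (Example \ref{ex:zero}). In case (a) the variety $Z$ may be singular, transcendental and arbitrarily far from the zero section. For example, any monic $G\in\cO(X)[z]$ defines a Higgs bundle $(\cO_X[z]/\partial_zG,\ d_XG)$ to which the theorem applies.

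The Lagrangian condition is optimal among conditions invariant under scaling.

\begin{introthm}\label{B}
Let $X$ be smooth and affinoid or quasi-Stein, and let $Z$ be the spectral variety of a Higgs bundle of rank $r$. Then $Z$ is Lagrangian if and only if, for every $c\in C^\times$, some pro-\'etale vector bundle of rank $r$ has spectral variety $cZ$.
\end{introthm}

Lagrangian Higgs bundles form a tensor category. One would therefore like to assemble the equivalences of Theorem \ref{A} into a single symmetric monoidal one. This is impossible.

\begin{introthm}\label{C}
Let $X$ be the analytic affine plane. The derived unipotent correspondence of Example \ref{ex:zero} does not extend to a symmetric monoidal functor $\mathcal C\to\Perf(X_\proet)$ on any full monoidal subcategory $\mathcal C\subset\DH(X)$ which contains the locally unipotent complexes and the line bundles $(\cO_X,df)$, $f\in\cO(X)$.
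\end{introthm}

\begin{remark}
For arbitrary $\wt X$ and isotropic $Z$ we reduce the problem to the vanishing of one class in coherent cohomology (Proposition \ref{prop:obs}). Conditions (a)--(c) serve only to kill this class, and we do not know whether they can be dropped. The field $C$ is less general than in \cite{SeN} because we use Hyodo--Kato theory; Section \ref{sec:higgs} and Theorem \ref{C} hold over any complete algebraically closed extension of $\QQ_p$. Away from the zero section the equivalences depend on choices.
\end{remark}

\subsection*{Strategy of proof}

The lift defines an $\hO$-torsor $\cP(\lambda)$ on $Z$. The correspondence exists as soon as this torsor is the logarithm of a multiplicative one, possibly after a correction coming from the formal neighbourhood of $Z$ (Section \ref{sec:higgs}).

We first attach a multiplicative torsor $P(\omega)$, functorially, to every closed $1$-form $\omega$ on a possibly singular rigid space (Theorem \ref{thm:P}). This amounts to solving a Frobenius equation in Hyodo--Kato cohomology. That cohomology is in general infinite-dimensional and non-separated, so we cannot argue with slopes. We use instead the contracting property of the Cartier operator.

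On a singular affinoid an $\hO$-torsor is not determined by its Hodge--Tate class. So it remains to prove that $\log P(\lambda)$ and $\cP(\lambda)$ agree locally. We deduce this from a study of K\"ahler differentials over $\QQ$ (Lemma \ref{lem:torsion}).

For Theorem \ref{C}, we show that a monoidal extension would lift entire functions to $B_2$ multiplicatively. This contradicts the discontinuity of $\overline{\QQ}\to B_2$.

\subsection*{Relation with other works}

The correspondence for small objects goes back to Faltings \cite{Fal} and Abbes--Gros--Tsuji \cite{AGT}; see \cite{AHL} for perfect complexes. Heuer \cite{HeuS} removed smallness for smooth proper spaces, and Cai--Liu \cite{CL} extended his result to singular ones.

For arbitrary smooth $X$, Bhatt and Zhang describe pro-\'etale complexes as Higgs complexes \emph{twisted} by a Simpson gerbe on $T^*X$ \cite[Thm.~4.2.2]{Bha}; see also \cite{RC,ALRS}. Given a lift, this gerbe splits near the zero section, and for proper $X$ it splits along spectral varieties. In their language, Theorem \ref{A} splits the gerbe on the formal neighbourhood of non-proper isotropic subvarieties. The passage from a splitting to an equivalence in Section \ref{sec:higgs} follows the ideas of Heuer and Bhatt--Zhang, which have a precursor in \cite{OV}. We claim no novelty for it.

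In rank one, Heuer \cite{HeuL} showed that exact forms are Higgs fields of pro-\'etale line bundles, and that on $\bA^n$ exactly the closed forms occur. Ertl--Gilles--Nizio\l{} \cite{EGN} showed that all closed forms occur on smooth Stein spaces. The idea of bringing Hyodo--Kato cohomology to this question is theirs. For higher rank we need singular spaces and functoriality, and for affinoids we must do without overconvergence.

\subsection*{Notations and conventions}

Rigid spaces are separated and are countable unions of affinoids. Let $k$ be the residue field of $C$ and $W=W(k)$. We fix $\varepsilon=(1,\zeta_p,\dots)$ and put $\mu=[\varepsilon]-1$, $\xi=\mu/\varphi^{-1}(\mu)$ and $t=\log[\varepsilon]$. We use $t$ to trivialize Tate twists. We write $\vartheta$ for Fontaine's map and $\theta$ for Higgs fields. Let $B$ be the Fargues--Fontaine ring, the completion of $\Ainf[1/p[p^\flat]]$ for the Gauss norms $|\cdot|_\rho$, $0<\rho<1$. The period sheaves attached to $B,B_2,B_\dR^+$ are $\BB,\BB_2,\BB_\dR^+$.

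We use the pro-\'etale site of \cite{Sch}, with projection $\nu$ to the \'etale site. Vector bundles, perfect complexes and the torsors below are the same on the quasi-pro-\'etale and $v$-sites, so they satisfy descent along proper surjections.

Let $\UU=1+\mathfrak m_C\hO^+$. There are exact sequences
\[
0\to\mu_{p^\infty}\to\UU\xrightarrow{\log}\hO\to0,\qquad
0\to\BB^{\varphi=p}\xrightarrow{t}\BB^{\varphi=p^2}\xrightarrow{\vartheta}\hO\to0,
\]
and the second maps to $0\to\hO\xrightarrow{t}\BB_2\to\hO\to0$. The map $\varphi-p^2$ is surjective on $\BB$ and on $B$, and $B^{\varphi=p^2}\to C$ is surjective. Moreover $\BB^{\varphi=p}=\lim_{u\mapsto u^p}\UU$, so a $\BB^{\varphi=p}$-torsor $P$ induces a $\UU$-torsor with logarithm $\vartheta P$. See \cite[\S II.2]{FS} for these facts.

For $f\in H^0(Z,\hO)$, let $T_f$ be the $\BB^{\varphi=p}$-torsor of lifts of $f$ to $\BB^{\varphi=p^2}$. Then $\partial f=\vartheta T_f$ is the $\hO$-torsor of lifts of $f$ to $\BB_2$. On smooth spaces we normalize $\HT\colon R^1\nu_*\hO\cong\Omega^1$ by $\HT(\partial f)=df$.

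\section{Pro-\'etale torsors and closed forms}

In this section we exponentiate closed forms on arbitrary rigid spaces, and compute the logarithm of the result locally.

\subsection{A Frobenius equation}

Let $M$ be a derived $p$-complete complex of $W$-modules and $D=H^1(M)$. Represent $M$ by a complex of $p$-complete torsion-free modules, and write $M\ho A$ for the termwise completed tensor product with $A=\Ainf,\cO_C,C$ or $B$. The first two rings carry the $p$-adic topology and are completed free $W$-modules. Completed direct sums of derived $p$-complete modules are exact. So for these two rings $H^1(M\ho A)$ is the derived completion $D\ho A$.

\begin{definition}
Suppose that $M$ has a Frobenius-semilinear endomorphism $\varphi$, and that $D$ has an endomorphism $V$, semilinear for the inverse Frobenius, with $\varphi V=p$. We call $(M,\varphi,V)$ \emph{Cartier-finite} if $V$ kills $D[p]$ and $D/p$ is a union of finite-dimensional $V$-stable subspaces.
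\end{definition}

\begin{proposition}\label{prop:section}
For Cartier-finite $(M,\varphi,V)$, the map $\vartheta\colon H^1(M\ho B)^{\varphi=p^2}\to H^1(M\ho C)$ has a section which is natural in $(M,\varphi,V)$.
\end{proposition}

\begin{proof}
We first construct a natural $\ZZ_p$-linear right inverse of
\[
\Psi=1-\xi\,(V\otimes\varphi^{-1})\quad\text{on } E=D\ho\Ainf .
\]
The operator $1-\xi\varphi^{-1}$ is surjective on $\Ainf$, because $u^p-\bar\xi u=y$ is solvable in $\cO_C^\flat$. Fix a $\ZZ_p$-linear right inverse $s$ of it.

Since $W[V]$ is left noetherian, $D/p^n$ is a union of $V$-stable submodules of finite length. By Fitting's lemma and Lang's theorem it is functorially the direct sum of a module on which $V$ is locally nilpotent and of $(D/p^n)^{V=1}\otimes_{\ZZ_p}W$. After tensoring with $\Ainf$, the operator $\Psi$ is bijective on the first summand and has the right inverse $1\otimes s$ on the second. This gives compatible natural right inverses on all $E/p^n$.

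Next, $V^n$ kills $D[p^n]$, so $\Psi$ is bijective on $E[p^n]=D[p^n]\otimes\Ainf$. The derived reduction modulo $p^n$ of the fibre of $\Psi$ is therefore $K_n=\ker(\Psi|E/p^n)$, placed in degree $0$. In particular the maps $K_{n+1}\to K_n$ are surjective. By derived completeness, $\Psi$ is surjective on $E$ with kernel $\lim K_n$. Hence a compatible system of solutions of $\Psi v=y$ modulo all $p^n$ comes from a unique solution in $E$. This gives the right inverse.

Now fix a $W$-linear section $\iota\colon\cO_C\to\Ainf$ of $\vartheta$, and put
\[
b_0=t[p^\flat]/\xi,\qquad b_n=p^{-2n}\varphi^n(b_0)=p^{-n}[p^\flat]^{p^n}\,t/\varphi^n(\xi)\in B .
\]
As $|\varphi^n(\xi)|_\rho\ge\rho$, we have $b_n\to0$. Also $\vartheta(b_0)\neq0$ and $\vartheta(b_n)=0$ for $n\geq1$.

Given $c\in D\ho\cO_C$, let $x_0=(1\otimes\iota)(c)$. Let $v$ be the chosen solution of $\Psi v=\varphi^{-1}(\mu)[p^\flat]x_0$, and set
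\[
x=\sum_{n\ge0}b_n\varphi^n(x_0)+\frac{t\xi}{\mu}\,(V\otimes\varphi^{-1})(v)\ \in H^1(M\ho B).
\]
The infinite sum is defined by the natural map of complexes $\prod_n(M\ho\Ainf)\to M\ho B$, $(m_n)\mapsto\sum b_nm_n$.

The operator $\varphi-p^2$ sends the sum to $-p^2b_0x_0$. Since $t/\mu\in B$ and $\varphi(t\xi/\mu)=pt/\mu$, it sends the last term to $p^2(t/\mu)\Psi v=p^2b_0x_0$. So $\varphi x=p^2x$, and $\vartheta(x)=\vartheta(b_0)c$. Invert $p$ and precompose with multiplication by $\vartheta(b_0)^{-1}$.
\end{proof}

For a semistable formal $\cO_C$-scheme $\mathfrak S$, let $M(\mathfrak S)=R\Gamma_{\mathrm{cris}}(\mathfrak S_k/W^0)$ be the integral log-crystalline (Hyodo--Kato) complex of its special fibre. For simplicial $\mathfrak S_\bullet$ we take the totalization.

\begin{lemma}\label{lem:cartier}
If $\mathfrak S_\bullet$ is a simplicial quasi-compact semistable formal scheme, then $M(\mathfrak S_\bullet)$ is Cartier-finite, functorially in $\mathfrak S_\bullet$.
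\end{lemma}

\begin{proof}
Let $Y_\bullet$ be the special fibre and $\mathcal M$ the log-crystalline complex on its \'etale site. Thus $\mathcal M/p$ is the log de Rham complex $\omega^\bullet$. Frobenius induces a semilinear isomorphism $\mathcal M\cong L\eta_p\mathcal M$, which modulo $p$ is the inverse Cartier isomorphism (\cite[Thm.~8.20]{BO}, \cite[2.24--2.25]{HK}). Multiplication by $p$ on $\tau^{\le1}\mathcal M$ factors canonically through $\tau^{\le1}L\eta_p\mathcal M$. So $V=\varphi^{-1}\circ p$ is defined on $\tau^{\le1}\mathcal M$, and hence on $D$.

The composite of $V$ with $\mathcal M\to\omega^\bullet$ is zero in degree $0$. In degree $1$ it sends a cocycle $z$ to $\mathsf C(z\bmod p)$, where $\mathsf C$ is the Cartier operator. The first fact shows that $V$ kills $H^0(Y_\bullet,(\tau^{\le1}\mathcal M)/p)$, which surjects onto $D[p]$. The second shows that for $x\in D$ there is a global form $\eta$ on $Y_\bullet$ such that
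\[
V^nx=[\mathsf C^{n-1}\eta]\quad\text{in } D/p\subset H^1(Y_\bullet,\omega^\bullet),\qquad n\geq 1.
\]

It remains to see that the forms $\mathsf C^n\eta$ span a finite-dimensional space. This is Anderson's argument \cite{And}. Restrict to a dense smooth affine open of $Y_0$ with invertible \'etale coordinates $x_i$. There $\mathsf C(\sum f_i\,d\log x_i)=\sum\psi(f_i)\,d\log x_i$ for a $p^{-1}$-linear operator $\psi$ on functions. Lift $\psi$ to a $p^{-1}$-linear operator on a polynomial ring. The lift satisfies $\deg\psi(f)\le(\deg f)/p+\mathrm{const}$, so each of its orbits has bounded degree.
\end{proof}

\subsection{The torsor attached to a closed form}

\begin{theorem}[{Bosco \cite[Thms.~3.14, 4.1]{Bos}}]\label{thm:bosco}
Let $\mathfrak S$ be a quasi-compact semistable formal scheme with generic fibre $S$. There is a $B$-linear, $\varphi$-equivariant isomorphism
\[
R\Gamma(S_\et,L\eta_tR\nu_*\BB)\simeq M(\mathfrak S)\ho B,
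\]
natural in $\mathfrak S$ at the level of derived $\infty$-categories.
\end{theorem}

In \cite{Bos} the right side appears as $(M(\mathfrak S)\ho B[U])^{N=0}$, where $U=\log[p^\flat]$. The monodromy $N$ is nilpotent on Hyodo--Kato cohomology, so $U\mapsto0$ gives the form above.

We recall the link with de Rham cohomology. On a smooth space, represent $R\nu_*\BB_\dR^+$ by a complex $\mathcal K$ of $t$-torsion-free sheaves in degrees $\ge0$. The rule $t^iy\mapsto[y]\in\mathcal H^i(\mathcal K/t)=\Omega^i$ defines a surjection
\begin{equation}\label{eq:eta}
\eta_t\mathcal K\to\Omega^\bullet,\qquad\text{which induces }(\eta_t\mathcal K)/t\simeq\Omega^\bullet
\end{equation}
by \cite[Prop.~6.12]{BMS}. Indeed the Bockstein is $d$ on functions by our normalization, hence on all forms by multiplicativity. As $\vartheta(t/\xi)\ne0$, we likewise have $(L\eta_tR\nu_*\BB)/\xi\simeq\Omega^\bullet$.

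\begin{definition}
A \emph{closed form} on a rigid space $Z$ is a family of closed $1$-forms on all smooth $S\to Z$, compatible with pullback.
\end{definition}

A compatible family of forms vanishes once it vanishes on a resolution $Z_0\to Z$. Indeed, a resolution of $S\times_ZZ_0$ surjects onto $S$, so pullback of forms to it is injective. In particular, if $Z$ is closed in a smooth $Y$ and $\omega\in\Omega^1(Y)$ is closed on the smooth locus of $Z_{\mathrm{red}}$, then $\omega$ defines a closed form on $Z$.

\begin{theorem}\label{thm:P}
To each closed form $\omega$ on a quasi-compact rigid space $Z$ one can attach a class $P(\omega)\in H^1(Z_\proet,\BB^{\varphi=p})$, compatibly with pullback, such that
\[
\HT(\vartheta P(\omega))=\omega,\qquad P(df)=T_f\quad\text{for } f\in H^0(Z,\hO).
\]
For arbitrary $Z$ there is a class $P(\omega)$ which restricts to this one on each quasi-compact open.
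\end{theorem}

\begin{proof}
By resolution of singularities and \cite{Har}, every quasi-compact admissible formal scheme receives a map from a quasi-compact semistable one which is a $v$-cover on generic fibres. The usual inductive construction gives a simplicial semistable $\mathfrak S_\bullet$ whose generic fibre $Z_\bullet$ is a hypercover of $Z$. It also shows that any two such are dominated by a third, and that any map of rigid spaces is covered by a map of such.

Let $M=M(\mathfrak S_\bullet)$. By Theorem \ref{thm:bosco} we have $H^1(M\ho C)=H^1(Z_\bullet,\Omega^\bullet)$. Proposition \ref{prop:section} and Lemma \ref{lem:cartier} lift the class of $\omega$ naturally to
\[
x\in H^1(Z_\bullet,L\eta_tR\nu_*\BB)^{\varphi=p^2}.
\]
Theorem \ref{thm:bosco} also gives $H^0(Z,\BB)=B^{\pi_0(Z)}$, so $H^1(Z,\BB)^{\varphi=p^2}=H^1(Z,\BB^{\varphi=p^2})$. Let $Q$ be the image of $x$ in this group under $L\eta_tR\nu_*\BB\to R\nu_*\BB$. It is independent of $\mathfrak S_\bullet$ and compatible with pullback. We claim that there is a unique $P\in H^1(Z,\BB^{\varphi=p})$ with $tP=Q$ and $\HT(\vartheta P)=\omega$.

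For existence, let $\mathcal K'\subset\eta_t\mathcal K$ be the preimage of $\Omega^{\ge1}$ under \eqref{eq:eta} on $Z_\bullet$. It is contained in $t\mathcal K$. The image of $x$ in $H^1(\eta_t\mathcal K)$ and the class $\omega\in H^1(\Omega^{\ge1})$ agree in $H^1(\Omega^\bullet)$, so they come from a class in $H^1(\mathcal K')$. Divide this class by $t$ and reduce modulo $t$. We obtain $a\in H^1(Z,\hO)$ with $\HT(a)=\omega$ and $ta=Q$ in $H^1(Z,\BB_2)$. The exact sequence
\[
0\to\BB^{\varphi=p}\to\BB^{\varphi=p^2}\oplus\hO\to\BB_2\to0
\]
now gives $P$ with $tP=Q$ and $\vartheta P=a$.

Two choices of $P$ differ by some $T_f$ with $df=0$. Then $f$ is locally constant, so $T_f$ is trivial. This proves the claim, and we put $P(\omega)=P$. Uniqueness gives compatibility with pullback. If $\omega=df$ then $Q=0$, so $P=T_f$.

A general $Z$ is an increasing union of quasi-compact opens $U_n$, and $H^1(Z,-)$ surjects onto $\lim H^1(U_n,-)$.
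\end{proof}

\subsection{The logarithm of $P(\omega)$}

Let $Y=\Spa A$ be a smooth affinoid and $Z\subset Y$ a reduced closed subspace. Let $\omega\in\Omega^1(Y)$ be closed on the smooth locus of $Z$. Write $[\omega]\in H^1(Y,\hO)\cong\Omega^1(Y)$ for the corresponding class.

Choose a hypercover $Z_\bullet\to Z$ by smooth spaces projective over $Z$, with $Z_0$ a resolution. By GAGA we also view them as regular projective $A$-schemes. By descent,
\[
\cO^\sn(Z):=H^0(Z,\hO)=\ker\big(\cO(Z_0)\rightrightarrows\cO(Z_1)\big).
\]
This defines a coherent sheaf $\cO^\sn$, the structure sheaf of the seminormalization.

\begin{lemma}\label{lem:poincare}
Let $z\in Z(C)$. After shrinking $Y$ around $z$, we have $\omega|_Z=df$ for some $f\in\cO^\sn(Z)$.
\end{lemma}

\begin{proof}
We may assume that the reduced fibre $F\subset Z_0$ over $z$ is a finite union of smooth closed subspaces $F_i$. The pullback of $\omega$ to $F_i$ is zero. Locally $F_i$ has a neighbourhood which is the product of $F_i$ with a polydisc \cite[Thm.~1.18]{Kie}. Radial integration converges on any smaller polydisc, and gives a primitive of $\omega$ which vanishes on $F_i$.

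At each point of $F$ there is only one germ of a primitive which vanishes at that point. So these germs glue along $F$. As $F$ is the intersection of the preimages of the affinoid neighbourhoods of $z$, after shrinking $Y$ we get a primitive $f\in\cO(Z_0)$ vanishing on $F$. The difference of its two pullbacks to $Z_1$ is locally constant and vanishes over $z$. By properness it vanishes after shrinking $Y$ again.
\end{proof}

\begin{lemma}\label{lem:torsion}
If $\omega|_Z=df$ with $f\in\cO^\sn(Z)$, then $[\omega]|_Z=\partial f$ in $H^1(Z,\hO)$.
\end{lemma}

\begin{proof}
Put $R=\cO^\sn(Z)$. The map $\partial\colon R\to H^1(Z,\hO)$ is a derivation. It induces an $R$-linear map $\delta\colon\Omega_{R/\QQ}\to H^1(Z,\hO)$ on abstract K\"ahler differentials.

\emph{Step 1: $\delta$ kills every $\eta=\sum a_j\,db_j$ which vanishes at the generic points of $\Spec R$.}
The class $\delta(\eta)$ is that of the torsor $\sum a_j\,\partial b_j$. Any choice of local lifts of the $b_j$ to $\BB_2$ gives a local section of this torsor.

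Let $R_0=\QQ[a_j,b_j]\subset R$ and $\eta_0=\sum a_j\,db_j\in\Omega_{R_0/\QQ}$. Each minimal prime of $R_0$ lies under one of $R$, and field extensions in characteristic $0$ are injective on differentials. So $\eta_0$ vanishes generically, and hence vanishes on a resolution $S\to\Spec R_0$. The map $R_0\to\hO$ lifts $v$-locally on $Z$ to a point of $S(\hO)$, since $S\to\Spec R_0$ is proper and surjective. It lifts further to $S(\BB_2)$, since $S$ is smooth over $\QQ$. This gives local sections of our torsor.

These sections glue if they are independent of the choices, which can be checked on geometric points. Let $C'$ be the field of such a point, and choose an abstract ring section $\sigma$ of $\BB_2(C')\to C'$. A lift of $w\in S(C')$ differs from $\sigma\circ w$ by a tangent vector at $w$, and tangent vectors pair to zero with $\eta_0$. So our section is the one defined by applying $\sigma$ to the values of the $b_j$. It depends neither on $w$ nor on its lift. Thus $\delta(\eta)=0$.

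\emph{Step 2.} Let $N$ be the kernel of the surjection $\Omega_{A/\QQ}\to\Omega^1(Y)$. The module $\Omega_{A/\QQ}$ is flat, because $A$ is a filtered colimit of smooth $\QQ$-algebras by Popescu's theorem. Since $\Omega^1(Y)$ is projective, $N$ is a direct summand, so it is flat.

On the scheme $Z_i$ there is an exact sequence
\[
0\to N\otimes_A\cO_{Z_i}\to\Omega_{Z_i/\QQ}\to\Omega^1_{Z_i}\to0,
\]
whose last term is the coherent sheaf corresponding to the analytic differentials. This is clear for $\mathbf P^n_A$. It passes to $Z_i\subset\mathbf P^n_A$ because the conormal sheaf injects into the analytic differentials.

Lift $\omega$ to $\omega'\in\Omega_{A/\QQ}$. By hypothesis the pullback of $\omega'-df\in\Omega_{R/\QQ}$ to $Z_0$ is a section of $N\otimes_A\cO_{Z_0}$. Its two pullbacks to $Z_1$ agree. By flatness it comes from an element $n\in N\otimes_AR$. Then $\omega'-df-n$ vanishes at the generic points, so $\delta$ kills it by Step 1.

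On $Y$, the map $\Omega_{A/\QQ}\to H^1(Y,\hO)=\Omega^1(Y)$ induced by $\partial$ is the natural surjection. Hence $\delta(n)=0$ and $\delta(\omega')=[\omega]|_Z$, which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:locallog}
We have $\vartheta P(\omega|_Z)=[\omega]|_Z$ in $H^1(Z,\hO)$.
\end{proposition}

\begin{proof}
The difference has trivial Hodge--Tate class on $Z_0$, so it lies in the submodule $H^1(Z_\bullet,\cO)$ of $H^1(Z,\hO)$. By Kiehl's finiteness theorem this is a finite $A$-module whose formation commutes with affinoid localization. So it suffices to prove vanishing near each classical point. There $\omega|_Z=df$ by Lemma \ref{lem:poincare}. Both sides then equal $\partial f$, by Theorem \ref{thm:P} and Lemma \ref{lem:torsion}.
\end{proof}

\section{Higgs bundles with given support}\label{sec:higgs}

We now explain how a multiplicative torsor on $Z$ yields a correspondence. Let $X$ be smooth and $H=\Sym T_X$. As in \cite{SeN}, $\DH(X)$ is the category of complexes of $H$-modules which are perfect over $\cO_X$. It satisfies \'etale descent \cite[\S2.2]{SeN}.

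\subsection{Splittings}

A \emph{chart} is an affinoid $U=\Spa A$ \'etale over $X$, with a map $(x_1,\dots,x_d)$ to the unit torus which is a composite of rational embeddings and finite \'etale maps. Its toric tower $U_\infty=\Spa A_\infty$ has group $\ZZ_p^d$, with generators $\gamma_i$. By \cite[Lemma 4.5]{Sch},
\begin{equation}\label{eq:tower}
A_\infty=\widehat{\bigoplus}_{a\in(\ZZ[1/p]\cap[0,1))^d}\,A\,x^a .
\end{equation}
The pro-finite-\'etale covers of such towers form a basis of $X_\proet$. Their rings of functions are flat over $A$, by \eqref{eq:tower} and almost purity. So $\nu^*$ is exact on coherent sheaves, and its values are acyclic on this basis.

Let $R$ be a coherent $\cO_X$-algebra, $\pi\colon Z=\Spa R\to X$ and $\cR=\nu^*R$. Locally on $X$, an integral model of $R$ gives a subsheaf $\cR^+\subset\cR$. By \cite[\S2.3]{HeuS}, the map $\exp\colon2p\cR^+\to1+2p\cR^+$ is an isomorphism, and the sheaves $\cR^+/p^n$ and $\cR^\times/(1+2p\cR^+)$ are pulled back from their analogues on $X_\et$. Let $\UU_R\subset\cR^\times$ consist of the units of which locally some $p^n$-th power lies in $1+2p\cR^+$. It has a logarithm $\UU_R\to\cR$.

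\begin{lemma}\label{lem:triple}
Functorially in $R$, a $\UU_R$-torsor on $X_\proet$ is the same as a triple consisting of an $\cR$-torsor $Q$, a $\UU$-torsor $P$ on $Z$, and an isomorphism $Q|_Z\cong\log P$ of $\hO_Z$-torsors.
\end{lemma}

\begin{proof}
By the facts just recalled, the cone of $p^n$ on $\cR^\times$ is the pullback of the cone of $p^n$ on $R^\times$, which is $\pi_*\mu_{p^n}[1]$. So $\log\colon\UU_R\to\cR$ is surjective, with kernel $\nu^{-1}\pi_*\mu_{p^\infty}$. This kernel is also the derived pro-\'etale pushforward $R\pi_*\mu_{p^\infty}$ \cite[Cor.~3.17]{Sch}. Hence $\UU_R$ is the homotopy fibre product of $\cR$ and $R\pi_*\UU$ over $R\pi_*\hO_Z$.
\end{proof}

A lift $\wt X$ defines the \emph{Higgs--Tate torsor} $\cP$ under $\nu^*T_X$. Its sections over an affinoid perfectoid $S$ are the $B_2$-morphisms $\Spa\BB_2(S)\to\wt X$ lifting $S\to X$. For a section $\tau$ of $R\otimes\Omega^1_X$, let $\cP(\tau)$ be its pushout along $\tau\colon T_X\to R$. Evaluating at a lift $\wt f$ of a function $f$ gives an isomorphism $\cP(df)\cong\partial f$. In particular the Hodge--Tate class of $\cP$ is the identity of $T_X$.

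Now let $Z$ be a spectral variety with ideal $I\subset H$. Put $R_n=H/I^n$, so that $\lim R_n$ is the structure sheaf $\cO_{\widehat Z}$ of the formal neighbourhood of $Z$. Let $\lambda_n\in R_n\otimes\Omega^1_X$ be the tautological section.

\begin{definition}
A \emph{splitting} along $Z$ is a compatible system of $\UU_{R_n}$-torsors whose system of logarithms is isomorphic to $(\cP(\lambda_n))_n$, \'etale locally on $X$.
\end{definition}

This notion does not depend on $\wt X$, since lifts are locally isomorphic. Any two splittings are \'etale locally isomorphic. Indeed, once their logarithms are identified they differ by a torsor under $\pi_*\mu_{p^\infty}$, which is \'etale locally trivial.

On a chart, put $\theta_i=x_i\,\partial/\partial x_i\in H$. We say that $Z$ is \emph{small} if $|\theta_i|\le|p|^2$ on $Z$. This always holds at a finite level of the toric tower. Over $U_\infty$, the torsor $\cP$ has the section $x_i\mapsto[x_i^\flat]$, with cocycle $\gamma_i\mapsto\theta_i$. So if $Z$ is small, the cocycle $\gamma_i\mapsto\exp(\theta_i)$ defines a splitting over $U$. We call it the \emph{standard} splitting.

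\subsection{The twisting functor}

A splitting gives invertible $\nu^*R_n$-modules $\mathcal L_n$. Put $\mathcal L=\lim\mathcal L_n$. By acyclicity, a local generator of $\mathcal L_1$ lifts to $\mathcal L$. So on our basis $\mathcal L$ is locally the $I$-adic completion of the flat $H$-module $\nu^*H$. It is therefore flat over $H$, with $\mathcal L/I^n=\mathcal L_n$ \cite[Tag 0912]{Stacks}. For $E\in\DH(X)$ supported on $Z$, put
\[
F(E)=\mathcal L\otimes^L_{\nu^{-1}H}\nu^{-1}E .
\]
This is pro-\'etale locally isomorphic to $\nu^*E$, so it is perfect.

For the standard splitting, $F$ is the local functor $\LS$ of Faltings: it descends $E\otimes_AA_\infty$ along the action $\exp(\theta_i)\otimes\gamma_i$. Every pro-\'etale vector bundle is \'etale locally of the form $\LS(E)$ for a small Higgs bundle $E$ \cite[Lemma 6.4, Thm.~6.5]{HeuM}. The fields induced by those of the $E$ glue to the \emph{canonical Higgs field} of Pan and Rodr\'iguez Camargo \cite[\S4]{HeuS}; this fixes our sign convention for it. For a line bundle coming from a $\UU$-torsor $P$ this field is $\HT(\log P)$.

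\begin{definition}\label{def:support}
A Higgs complex is \emph{supported on $Z$} if its cohomology sheaves are locally killed by a power of $I$. A pro-\'etale vector bundle is supported on $Z$ if the same holds for the action of $H$ through its canonical Higgs field. A pro-\'etale perfect complex is supported on $Z$ if, \'etale locally, it has the form $\LS(E)$ with $E$ supported on $Z$, for a chart in which $Z$ is small.
\end{definition}

The last condition is independent of the chart, because splittings are locally unique. For vector bundles it agrees with the previous one, by the results just quoted.

\begin{proposition}\label{prop:equiv}
For any splitting along $Z$, the functor $F\colon\DH(X)_Z\to\Perf(X_\proet)_Z$ is an equivalence. It restricts to an exact equivalence $\Higgs(X)_Z\simeq\VB(X_\proet)_Z$ which preserves ranks and spectral varieties.
\end{proposition}

\begin{proof}
The functor is a morphism of \'etale stacks and is locally isomorphic to $\LS$. It is locally essentially surjective by definition. So it suffices to show that $\LS$ is fully faithful on a chart where $Z$ is small. By d\'evissage we may consider two finite $R_1(U)$-modules $E,E'$.

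The Koszul complex of the $\gamma_i-1$ on the pushforward of $\hO_{U_\infty}$ resolves $\hO_U$. The map induced by $\LS$ on mapping complexes is therefore the composite
\[
\RHom_H(E,E')\to R\Gamma\big(\ZZ^d,\RHom_A(E,E')\big)\to R\Gamma\big(\ZZ^d,\RHom_A(E,E')\otimes_AA_\infty\big).
\]
The middle term is $\RHom_{A[\ZZ^d]}(E,E')$. The map $\gamma_i\mapsto\exp(\theta_i)$ is an open immersion on the polydisc $|\theta_i|\le|p|^2$. It thus identifies the completions of $H$ and $A[\ZZ^d]$ along $Z$, and the first arrow is an isomorphism.

For the second arrow, let $N=\operatorname{Ext}^j_A(E,E')$. The operator $\gamma_i-1$ has spectral radius at most $|p|^2<|\zeta_p-1|$ on $N$. On a summand $Nx^a$ of $N\otimes_AA_\infty$ with $a_i\ne0$, it is replaced by $\zeta\gamma_i-1$ for a $p$-power root of unity $\zeta\neq1$. This operator is invertible, and its inverse is bounded independently of $a$. So the completed sum of the summands with $a\ne0$ is acyclic, as required.

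The assertions on bundles follow from the faithful flatness of $A\to A_\infty$ and the local description of the canonical Higgs field.
\end{proof}

\begin{example}\label{ex:zero}
Let $Z$ be the zero section. Then $\lambda_1=0$, so the trivial $\UU$-torsor and Lemma \ref{lem:triple} give a canonical splitting $\exp\cP$. The resulting functor $F_0$ twists $\nu^*E$ by $\cP$, where $\nu^*T_X$ acts through the exponential of the Higgs field. This action is diagonal on tensor products, so $F_0$ is symmetric monoidal.

Coherent sheaves on $X$ locally have finite free resolutions. Hence, on either side, the complexes supported on the zero section are the locally derived unipotent ones. Being exact and unital, $F_0$ also matches the locally unipotent bundles. This is the statement of the main theorem of \cite{SeN}.
\end{example}

\section{The correspondence}

We combine the two previous sections to prove Theorem \ref{A}, and then establish its limits.

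\subsection{Constructing a splitting}

Fix a lift $\wt X$ and an isotropic spectral variety $Z$. The pullback of $\cP$ to $T^*X$, pushed out along $\lambda$, is an $\hO$-torsor $\cP(\lambda)$ with Hodge--Tate class $\lambda$. Its restriction to $Z$ is $\cP(\lambda_1)|_Z$. Put
\[
\kappa=\vartheta P(\lambda|_Z)-\cP(\lambda)|_Z\in H^1(Z_\proet,\hO).
\]
By Proposition \ref{prop:locallog}, $\kappa$ vanishes locally for the analytic topology. So it lies in the subgroup $H^1(Z,\cO^\sn)$.

\begin{proposition}\label{prop:obs}
If $\kappa$ vanishes in the cokernel of $H^1(Z,\cO_{\widehat Z})\to H^1(Z,\cO^\sn)$, then there is a splitting along $Z$.
\end{proposition}

\begin{proof}
A preimage of $\kappa$ gives a compatible system of $R_n$-torsors, trivial over the affinoid opens of $X$. Add it to $(\cP(\lambda_n))_n$. The resulting system restricts to $\vartheta P(\lambda|_Z)$ on $Z$, which is the logarithm of a $\UU$-torsor. Apply Lemma \ref{lem:triple}.
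\end{proof}

\begin{lemma}\label{lem:dR}
The hypothesis of Proposition \ref{prop:obs} holds if $\cP(\lambda)|_Z$ lifts to $H^1(Z,\BB_\dR^+)$.
\end{lemma}

\begin{proof}
The class $\vartheta P(\lambda|_Z)$ lifts as well, so $\kappa$ has a lift $\wt\kappa$. Let $\mathcal K$ be the derived pushforward of $\BB_\dR^+$ to the \'eh-site of $Z$. This site is locally smooth, so \eqref{eq:eta} applies to it.

The cone of $\tau^{\le1}L\eta_t\mathcal K\to\tau^{\le1}\mathcal K$ is the sheaf $\mathcal H^1(\mathcal K)/t\subset\Omega^1_\eh$, placed in degree $1$. Since $\HT(\kappa)=0$, the class $\wt\kappa$ comes from $H^1(L\eta_t\mathcal K)$. Reducing modulo $t$, we find a class in $H^1(Z_\eh,\Omega^\bullet)$ whose image in $H^1(Z_\eh,\cO)$ is $\kappa$.

By Guo's comparison \cite[Thm.~1.2.1]{Guo}, restriction identifies the de Rham cohomology of the formal completion of $T^*X$ along $Z$ with $H^*(Z_\eh,\Omega^\bullet)$. Projecting to forms of degree $0$ gives a class in $H^1(Z,\cO_{\widehat Z})$. It maps to $\kappa$, because $H^1(Z,\cO^\sn)\to H^1(Z_\eh,\cO)$ is injective.
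\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We check the hypothesis of Proposition \ref{prop:obs}. In case (a), $H^1(Z,\cO^\sn)=0$ by the theorems of Tate and Kiehl. In case (b), $\cO^\sn=\cO_Z$, and $\cO_{\widehat Z}\to\cO_Z$ has a section because $Z$ is \'etale over $X$.

In case (c) we use Lemma \ref{lem:dR}. Its hypothesis is stable under scaling, so assume that $Z$ is defined over $K$. Let $S\to Z$ be a map defined over $K$ with $S$ smooth. By the Poincar\'e lemma \cite[Cor.~6.13]{Sch}, the primitives of $\lambda$ in $\mathrm{Fil}^1\cO\BB_{\dR,S}^+$ form a torsor under $t\BB_\dR^+$. It is functorial in $S$, so it descends to $Z$. The Faltings extension $\mathrm{gr}^1\cO\BB^+_{\dR,S}$ is the sheaf of affine functions on the Higgs--Tate torsor of the canonical lift of $S$. So modulo $t^2$ we obtain the torsor of affine functions with linear part $\lambda$. This is the torsor of trivializations of $\cP(\lambda)$, functorially in $S$. Hence $\cP(\lambda)|_Z$ lifts to $\BB_\dR^+$.

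In all three cases Proposition \ref{prop:equiv} gives the equivalences. Suppose that $Z$ contains the zero section. Then $F(\cO_X,0)$ is \'etale locally trivial, so it equals $\nu^*L$ for a line bundle $L$ on $X$. The equivalence $F\otimes\nu^*L^{-1}$ preserves the unit. It therefore preserves cohomology, which on both sides is the complex of maps from the unit.
\end{proof}

\subsection{Necessity of the Lagrangian condition}

We use two results of Heuer \cite[Thm.~1.3 and \S6]{HeuL}. A pro-\'etale line bundle is determined by its Higgs field up to an analytic line bundle. On $\bA^n$, the Higgs fields of line bundles are exactly the closed forms.

\begin{proof}[Proof of Theorem \ref{B}]
If $Z$ is Lagrangian, then so is $cZ$, and we apply Theorem \ref{A} to $(E,c\theta)$.

For the converse, call a $1$-form \emph{realizable} if it is the Higgs field of a pro-\'etale line bundle. Realizable forms make up a group which is stable under pullback. Exact forms are realizable, by $T_f$. On a closed bidisc all sufficiently small forms are realizable. Indeed $\partial x$ and $\partial y$ come from torsors under $p^{-N}\hO^+$ for some $N$, so $a\,\partial x+b\,\partial y$ can be exponentiated for small functions $a,b$.

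Assume that $Z$ is not Lagrangian, and that each $p^{-n}Z$ is the spectral variety of a bundle $V_n$ of rank $r$. Each component of $Z$ dominates a component of $X$. So there is a polydisc in $X$ over which $Z$ is a disjoint union of graphs of $1$-forms, one of which, $\omega$, has $d\omega\ne0$ at the origin. Over this polydisc $V_n$ has a direct summand of some rank $1\le m\le r$ supported on the graph of $p^{-n}\omega$. Its determinant has Higgs field $mp^{-n}\omega$. Hence $r!\,p^{-n}\omega$ is realizable for all $n$.

On a suitable coordinate plane we can write $\omega=dg+ax\,dy+\omega'$, where $g$ is a polynomial, $a\ne0$, and the coefficients of $\omega'$ vanish to order $2$ at the origin. Pull back $r!\,p^{-2n}\omega$ along $(x,y)\mapsto(p^nx,p^ny)$. On any given bidisc the result is the sum of an exact form, of $r!\,ax\,dy$, and of a form which tends to $0$ as $n\to\infty$.

So $r!\,ax\,dy$ is realizable on every bidisc. The realizing line bundles are unique up to isomorphism, so they glue to a line bundle on $\bA^2$. Its Higgs field is not closed, a contradiction.
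\end{proof}

\subsection{Failure of monoidality}

\begin{proof}[Proof of Theorem \ref{C}]
Let $x,y$ be the coordinates and $\mathfrak m=(x,y)\subset\cO(X)$. All lifts of $X$ are isomorphic, so we take $\wt X=\bA^2_{B_2}$. Suppose that a symmetric monoidal $F$ extends $F_0$.

\emph{Step 1: an additive lifting of functions.}
Let $J$ be either $\mathfrak m$, or $(h)$ with $h=y+u(x)$ and $u\in x\cO(\bA^1)$. Lift it to $\wt J=(x,y)$ or $\wt J=(\wt h)$, where $\wt h=y+\wt u$ and $\wt u$ is a lift of $u$ divisible by $x$.

For $f\in J^2$, the Higgs module $(\cO/J^n,df)=(\cO/J^n,0)\otimes(\cO,df)$ is supported on the zero section. Its image under $F_0$ is the invertible $\hO/J^n$-module $\exp\cP(df)$. With $L_f=F(\cO,df)$, the monoidal structure gives isomorphisms
\[
\tau_f\colon\exp\cP(df)\iso L_f\otimes^L\hO/J^n .
\]
They are compatible with changing $n$ and $J$, and they take sums of functions to tensor products.

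The complex $L_f$ is invertible, and $\tau_f$ shows that it sits in degree $0$. By Proposition \ref{prop:equiv}, applied locally, its Higgs field is congruent to $df$ modulo every $J^n$, so it equals $df$. Hence $L_f$ is isomorphic to the line bundle defined by $T_f$. The isomorphism is unique up to $\cO(X)^\times=C^\times$.

A lift $\wt f\in\wt J^2+tJ$ of $f$ gives an isomorphism $\cP(df)\cong\partial f$. Over the zero locus of $J$, both $\cP(df)$ and $T_f$ have a zero section. The isomorphism respects these sections, because $\wt f$ vanishes at every $\BB_2$-point lifting a point of that locus. By Lemma \ref{lem:triple} we obtain an isomorphism $e(\wt f)$ with the same source and target as $\tau_f$. It is multiplicative in $\wt f$, and $e(\wt f+ta)=\exp(a)e(\wt f)$ for $a\in J$.

The zero locus of $J$ is a point or an affine line. So every unit on its formal neighbourhood is uniquely $c\exp(a)$, with $c\in C^\times$ and $a$ in the completed ideal. Write $\tau_f=c\exp(a)e(\wt f)$ and put $\Lambda_J(f)=\wt f+ta$. This is independent of the choices and additive in $f$. For $f\in(h^2)$, the expansion of $\Lambda_{(h)}(f)$ at the origin is $\Lambda_{\mathfrak m}(f)$.

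We have thus constructed an additive lifting $\Lambda=\Lambda_{\mathfrak m}\colon\mathfrak m^2\to B_2[[x,y]]$. For all $h$ as above and all $g\in\cO(X)$ it satisfies
\begin{equation}\label{eq:Lambda}
\Lambda(h^2g)\in\wt h^2\wt g+t\,h\,C[[x,y]],\qquad \Lambda(y^2g)\in\cO(\bA^1_{B_2})[[y]].
\end{equation}

\emph{Step 2: a multiplicative lifting.}
For $0\ne u\in x\cO(\bA^1)$ write
\[
\Lambda(y^4)=y^4+ta_0,\qquad\Lambda(y^3u)=y^3\wt u+ta_1,\qquad\Lambda(y^2u^2)=y^2\wt u^2+ta_2 .
\]
Apply \eqref{eq:Lambda} with $g=y^2$ and $h=y+qu$, for $q\in\ZZ$. It shows that $y+qu$ divides $a_0+2qa_1+q^2a_2$. Hence $y+qu$ divides $u^2a_0-2yua_1+y^2a_2$. This element of $C[[x,y]]$ has infinitely many prime divisors, so it is zero. Equivalently,
\[
\Lambda(y^3u)^2=\Lambda(y^4)\Lambda(y^2u^2).
\]
By polarization, $\Lambda(y^3u)\Lambda(y^3v)$ depends only on $uv$. Therefore $u\mapsto\Lambda(y^3xu)/\Lambda(y^3x)$ is a ring homomorphism on $\cO(\bA^1)$. By \eqref{eq:Lambda} it takes values in $\cO(\bA^1_{B_2})[1/x]((y))$. Its terms which are non-constant in $y$ are multiples of $t$. So its constant term is a ring homomorphism
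\[
\rho\colon\cO(\bA^1)\to\cO(\bA^1_{B_2})[1/x],\qquad\rho(u)\equiv u\pmod t .
\]

\emph{Step 3: no such $\rho$ exists.}
Write $\rho(x)=x+t\,r(x)$. Put $z_n=1+p^n$ and $\wt z_n=z_n-t\,r(z_n)$ for $n\ge1$. The $\wt z_n$ converge to a unit of $B_2$. So for each $u$ the sequence $\rho(u)(\wt z_n)$ is bounded in the Banach algebra $B_2$.

The homomorphism $u\mapsto\rho(u)(\wt z_n)$ kills $x-z_n$. It is therefore $u\mapsto\sigma_n(u(z_n))$ for a ring section $\sigma_n\colon C\to B_2$. On $\overline{\QQ}$ there is only one such section $\sigma$, and
\[
\sigma(\zeta_{p^m})=[\varepsilon^{1/p^m}]\,(1-t/p^m).
\]
This is unbounded in $m$, so $\sigma$ is unbounded on every ball of $\overline{\QQ}$.

We can thus choose $c_n\in\overline{\QQ}$ inductively, with $|c_n|\le|p|^{n^2}$, so that the entire function $u=\sum_nc_n\prod_{i<n}(x-z_i)$ satisfies $\|\sigma(u(z_n))\|>n$ for all $n$. This contradicts the boundedness of $\rho(u)(\wt z_n)$.
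\end{proof}

\end{document}
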